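\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\BOPI}{{\rm BOPI}}
\newcommand{\POP}{{\rm POP}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\begin{document}
\title[The Oka property with arbitrary parameters]
{The parametric Oka property for arbitrary parameter spaces}
\author{Claude}
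\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi\colon E\to B$ be a holomorphic map of reduced complex spaces which has the basic Oka property with interpolation. We prove that $\pi$ has the parametric Oka property, with approximation and jet interpolation, for every topological parameter space and every subspace of it. This was previously known for submersions and compact Hausdorff parameter spaces. It follows that the holomorphic maps from any Stein space to any Oka manifold form a strong deformation retract of the space of continuous maps, which answers a question of L\'arusson. It also follows that Oka maps induce Hurewicz fibrations between spaces of holomorphic maps.
\end{abstract}
\maketitle

\section{Oka properties and their parameter spaces}
\label{sec:intro}

We show in this paper that the Oka principle for liftings holds for {\em all} continuous families as soon as it holds, with interpolation, for individual liftings. Let $\pi\colon E\to B$ be any holomorphic map with the latter property, $X$ a Stein space, and $P$ an arbitrary topological space. If $f\colon X\times P\to B$ is a continuous family of holomorphic maps, then every continuous lifting $F$ of $f$ can be deformed, through liftings, to a family of holomorphic maps $X\to E$. The deformation does not move those members of the family that are already holomorphic, and it satisfies the usual approximation and interpolation conditions. The full statement is Theorem \ref{th:main}.
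\[
	\xymatrix{ & E \ar[d]^{\pi} \\
	           X\times P \ar[r]_{f} \ar[ur]^{F} & B }
\]

Write $\cC(X,Y)$ and $\cO(X,Y)$ for the spaces of continuous and of holomorphic maps, with the compact-open topology. If $Y$ is an Oka manifold, we may take $\cC(X,Y)$ itself as the parameter space. We find that $\cO(X,Y)$ is a strong deformation retract of $\cC(X,Y)$ for every Stein space $X$ (Theorem \ref{th:spaces}).

Let us fix the terminology. Complex spaces are reduced, Hausdorff and second countable. Subvarieties are closed complex subvarieties unless stated otherwise. We denote by $\dist$ any metric inducing the topology of a complex space. A {\em lifting} of $f\colon X\to B$ is a map $F\colon X\to E$ with $\pi\circ F=f$. For a map $F$ defined on $X\times P$ we write $F_p=F(\cdot,p)$. Our only hypothesis on $\pi$ will be the following.

\smallskip
\noindent\textbf{Basic Oka Property with Interpolation (BOPI):}
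{\em Whenever $X'$ is a subvariety of a Stein space $X$ and $f\colon X\to B$ is holomorphic, every continuous lifting of $f$ whose restriction to $X'$ is holomorphic can be joined to a holomorphic lifting by a homotopy of liftings that is fixed on $X'$.}
\smallskip

A complex manifold $Y$ is said to have an Oka property if the map $Y\to point$ has it. The manifolds with BOPI are exactly the {\em Oka manifolds} \cite[Proposition 5.15.1]{F:book}.

\begin{definition}
\label{def:POP}
\textbf{(Parametric Oka Property (POP))}
Let $P$ be a topological space and $P_0\subset P$ any subset. Let $X$ be a Stein space, $X'\subset X$ a subvariety, and $K\subset X$ a compact $\cO(X)$-convex set. A continuous map $F\colon X\times P\to E$ is {\em admissible on $K$} if
\begin{itemize}
\item[(a)] $f_p=\pi\circ F_p$ is holomorphic on $X$ for all $p\in P$,
\item[(b)] there is an open set $U\supset K$ such that $F_p|_U$ and $F_p|_{X'}$ are holomorphic for all $p\in P$, and
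\item[(c)] $F_p$ is holomorphic on $X$ for all $p\in P_0$.
\end{itemize}
The map $\pi$ has \POP\ {\em for the pair} $(P,P_0)$ if, for all such data and every continuous function $\epsilon\colon P\to(0,\infty)$, there is a homotopy $F^t\colon X\times P\to E$ $(t\in[0,1])$ of liftings of $f=\pi\circ F$, starting at $F^0=F$, such that
\begin{itemize}
\item[(i)] $F^1_p$ is holomorphic on $X$ for all $p\in P$,
\item[(ii)] all maps $F^t_p$ are holomorphic on a common neighborhood of $K$, and $\dist(F^t_p(x),F_p(x))<\epsilon(p)$ for $x\in K$,
\item[(iii)] the homotopy is fixed on $(X\times P_0)\cup(X'\times P)$. \qed
\end{itemize}
\end{definition}

Building on work of Gromov \cite{Gromov} and on \cite{FP}, Forstneri\v c proved that subelliptic submersions have POP for compact Hausdorff pairs \cite[Theorem 4.2]{F:inv}. He then showed that the basic Oka property, with approximation and interpolation, implies POP for pairs of compact sets in Euclidean spaces. This was done first for manifolds \cite{F:manifolds} and then for holomorphic submersions \cite{F:maps}; maps other than submersions were left aside. The most general result for submersions is due to Kusakabe \cite[Theorem 1.3 and Sect.\ 5.1]{Kusakabe}. He proved that POP for compact Hausdorff pairs is equivalent to convex ellipticity, and also to the other standard Oka properties, BOPI among them. In particular, stratified subelliptic submersions and stratified fiber bundles with Oka fibers have BOPI (see also \cite{F:maps}). A Serre fibration with POP for compact pairs is called an {\em Oka map}.

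Compactness of $P$ is essential in these proofs, which treat finitely many pieces of $P$ in turn. They show that $\cO(X,Y)\hookrightarrow\cC(X,Y)$ is a weak homotopy equivalence when $Y$ is Oka. L\'arusson \cite{L:ANR} asked whether $\cO(X,Y)$ is a strong deformation retract of $\cC(X,Y)$, and observed that this amounts to allowing all parameter spaces. He proved it, without approximation or interpolation, when $X$ is a Stein manifold with a strictly plurisubharmonic Morse exhaustion function having finitely many critical points; see also \cite[Sect.\ 3]{F:ICM}. His proof shows that both mapping spaces are absolute neighborhood retracts (ANR). As he pointed out, this fails already for $X=\C\setminus\mathbb N$ and $Y=\C^*$, a case that he settled by means of Weierstrass products.

Our main theorem says that, for every holomorphic map,
\[
	\BOPI\ \Longleftrightarrow\ \POP\ \text{for all pairs } P_0\subset P \text{ of topological spaces}.
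\]
Thus the hypothesis cannot be weakened and the class of parameter spaces cannot be enlarged. The following consequences are proved in Sec.\ \ref{sec:spaces}.

\begin{theorem}
\label{th:spaces}
Let $\pi\colon E\to B$ be a holomorphic map with \BOPI, and let $X'$ be a subvariety of a Stein space $X$.
\begin{itemize}
\item[(i)] The space $\{F\in\cC(X,E)\colon \pi\circ F\in\cO(X,B)\}$ admits a strong deformation retraction onto $\cO(X,E)$ which preserves $\pi\circ F$. In particular, $\cO(X,Y)$ is a strong deformation retract of $\cC(X,Y)$ for every Oka manifold $Y$.
\item[(ii)] If $\pi$ is a Hurewicz fibration, then so is the map
\[
	\cO(X,E)\to \cO(X,B)\times_{\cO(X',B)}\cO(X',E),\quad F\mapsto(\pi\circ F,F|_{X'}).
\]
\item[(iii)] Suppose that $\pi$ is a Serre fibration between connected complex manifolds. If one of $E$ and $B$ has \BOPI, then both have \POP\ for all pairs of topological spaces.
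\end{itemize}
\end{theorem}

Part (iii) extends the ascent and descent theorem \cite[Theorem 1.2]{F:inv} to all parameter spaces. Part (ii) applies in particular to the restriction map $\cO(X,Y)\to\cO(X',Y)$ when $Y$ is Oka; POP for compact pairs only yields a Serre fibration.

\begin{corollary}
If $X$ is a finitely dominated Stein manifold and $Y$ is an Oka manifold, then $\cO(X,Y)$ is an {\rm ANR}.
\end{corollary}

\begin{proof}
For finitely dominated $X$ the space $\cC(X,Y)$ is an ANR \cite{L:ANR}, and $\cO(X,Y)$ is a retract of it.
\end{proof}

\begin{remark}
The proof of the main theorem uses neither sprays nor gluing on Cartan pairs. After a small deformation, and over a compact part of $X$, we factor the family $F$ through auxiliary Stein spaces indexed by the nerve of a covering of $P$. The family then enters only through $f_p$, a partition of unity, and some vector valued functions. It remains to apply BOPI once for each simplex and to solve a linear problem.

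Several ingredients have a history. Applying the basic Oka property on Stein neighborhoods of graphs is an idea from \cite{F:manifolds,F:maps}, also used in \cite{Kusakabe}. Complexes of holomorphic maps indexed by a nerve appear in \cite{Gromov,FP}, for coverings of $X$. Turning approximation into interpolation by a proper embedding is due to L\'arusson \cite{L:cylinders}, and so is the use of interpolation on the boundaries of complex affine simplices \cite{L:simplices}. Michael's selection theorem was used for a similar purpose in \cite[Proposition 4.4]{F:inv}. \qed
\end{remark}

\section{Subimmersions and fiberwise retractions}
\label{sec:sub}

Since $\pi$ is not assumed to be a submersion, we first determine its local structure.

\begin{definition}
\label{def:sub}
A holomorphic map $\pi\colon E\to B$ is a {\em subimmersion} if $E$ is covered by open sets $E_\alpha$ admitting biholomorphic maps
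\[
	(\pi,y_\alpha)\colon E_\alpha\to B_\alpha\times Q_\alpha,
\]
where $B_\alpha$ is a locally closed subvariety of $B$ and $Q_\alpha$ is an open ball in a complex Euclidean space, possibly of dimension zero. \qed
\end{definition}

Submersions correspond to the case when the sets $B_\alpha$ are open. If $e\in E_\alpha\cap E_\beta$, then $B_\alpha$ and $B_\beta$ have the same germ at $\pi(e)$, because $\pi(E_\alpha\cap E_\beta)$ is open in each of them.

\begin{theorem}
\label{th:structure}
Every holomorphic map with \BOPI\ is a subimmersion.
\end{theorem}

\begin{proof}
Fix $e\in E$. Applying BOPI to small Stein representatives, we see that the germ of $\pi$ at $e$ has the following property.
\begin{itemize}
\item[($*$)] Let $(Z',z)\subset(Z,z)$ be germs of complex spaces and $\Phi\colon (Z,z)\to(E,e)$ a continuous germ such that $\pi\circ\Phi$ and $\Phi|_{Z'}$ are holomorphic. Then, near $z$, there is a homotopy of liftings of $\pi\circ\Phi$, fixed on $Z'$, from $\Phi$ to a holomorphic map.
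\end{itemize}
Write $(E,e)\cong(E_1,e_1)\times(\C^d,0)$, with $\pi$ independent of the second factor and $d$ as large as possible. The induced germ $E_1\to B$ again satisfies ($*$). Indeed, we may apply ($*$) to $(\Phi,0)$ and project to $E_1$; the homotopy is fixed at $z$, so near $z$ it stays in the product chart. We may therefore assume that no factor $\C$ splits off, and must show that $\pi$ is an embedding near $e$. Embed the germs so that $e=0\in E\subset\C^m$ and $\pi(e)=0\in B\subset\C^n$.

We first show that $0$ is isolated in $Y=\pi^{-1}(0)$. Suppose that it is not. Analytic sets are triangulable, hence neighborhood retracts, so there is a continuous retraction germ $(\C^m,0)\to(Y,0)$. It lifts a constant map, and ($*$) with $Z'=Y$ gives a holomorphic retraction germ $\rho\colon(\C^m,0)\to(Y,0)$. As $\rho$ has fixed points accumulating at $0$, its differential at $0$ is nonzero. Restricting $\rho$ to a line, we get a holomorphic curve $\gamma\colon(\C,0)\to(Y,0)$ with $\gamma'(0)\ne0$.

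In $E\times\C^2$ consider the germs at the origin of the sets
\[
	C=\{(0,\zeta,\zeta^2)\colon \zeta\in\C\},\quad
	Z=(E\times\C\times\{0\})\cup C,\quad
	Z'=(E\times\{(0,0)\})\cup C.
\]
Define $\Phi\colon Z\to E$ by $\Phi(x,\zeta,0)=x$ and $\Phi(0,\zeta,\zeta^2)=\gamma(\zeta)$. The two parts of $Z$ meet only at the origin, so $\Phi$ is continuous. It lifts the holomorphic map $(x,\zeta,w)\mapsto\pi(x)$. On $Z'$ it equals $x+\gamma(\zeta)$, and so it is holomorphic there. By ($*$) there is a holomorphic lifting $G$ with $G=\Phi$ on $Z'$. Extend $G$ and $\pi$ holomorphically to the ambient Euclidean spaces, and put
\[
	V(x)=\frac{\partial G}{\partial\zeta}(x,0,0).
\]
Differentiation along $C$ gives $V(0)=\gamma'(0)\neq0$. For $x\in E$ the curve $\zeta\mapsto G(x,\zeta,0)$ passes through $x$ and lies in a fiber of $\pi|_E$. Hence the vector field $V$ maps the ideal of $E$ into itself, and $V\pi=0$ on $E$. Along a trajectory of $V$, generators of that ideal satisfy a homogeneous linear system of differential equations. Thus the flow of $V$ preserves $E$, and it preserves $\pi|_E$. Straightening $V$ splits off a factor $\C$ (cf.\ \cite{Rossi}), a contradiction.

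So $\pi$ is a finite germ. Let $\nu\colon(E,0)\to(\C^N,0)$ have as components those of $\pi$ and all monomials of degrees $2$ and $3$ in the coordinates of $\C^m$. This germ is finite and injective, so it is a homeomorphism onto an analytic germ $(Z,0)$. Its inverse is a continuous lifting of the coordinate projection $Z\to B$. Apply ($*$) with $Z'=\{0\}$. The resulting homotopy is constant near $0$, since the fibers of $\pi$ are finite there. Hence $\nu^{-1}$ is holomorphic. The components of $\nu$ therefore span $\mathfrak m/\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal of $\cO_{E,0}$. The monomials belong to $\mathfrak m^2$, so the components of $\pi$ already span. This means that $\pi$ is an embedding near $0$.
\end{proof}

\begin{remark}
Every holomorphic immersion has BOPI, so one cannot conclude that $\pi$ is a submersion. The use of singular sources is essential: continuous liftings through $z\mapsto z^2$ of holomorphic functions on manifolds are always holomorphic. For the failure of interpolation in singular targets, compare \cite{LL}. \qed
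\end{remark}

The next result allows us to form convex combinations of any number of nearby points in a fiber. It is a variant of a standard construction for fiberwise neighborhood retracts (cf.\ \cite{Dold}).

\begin{proposition}
\label{prop:retraction}
Let $\pi\colon E\to B$ be a subimmersion. There are a real Hilbert space $H$, a subset $\cR\subset B\times H$, and continuous maps $j\colon E\to H$ and $r\colon\cR\to E$ with $\pi(r(b,h))=b$, such that the following hold for every $e\in E$.
\begin{itemize}
\item[(a)] $(\pi(e),j(e))\in\cR$ and $r(\pi(e),j(e))=e$.
\item[(b)] There are open sets $B_e\ni\pi(e)$ and $H_e\ni j(e)$, and a subvariety $B'_e$ of $B_e$, such that $\cR\cap(B_e\times H_e)=B'_e\times H_e$.
\end{itemize}
\end{proposition}

\begin{proof}
Take a locally finite covering by charts $E_\alpha$ $(\alpha=1,2,\ldots)$ as in Def.\ \ref{def:sub}. Identifying $Q_\alpha$ topologically with $\R^{d_\alpha}$, we obtain homeomorphisms $\phi_\alpha=(\pi,y_\alpha)\colon E_\alpha\to B_\alpha\times\R^{d_\alpha}$. Choose continuous functions $\psi_\alpha\colon E\to[0,1]$ with $\supp\psi_\alpha\subset E_\alpha$ and $\max_\alpha\psi_\alpha=1$. Let $H$ be the Hilbert sum of the spaces $\R\times\R^{d_\alpha}$, and set $j=(\psi_\alpha,\psi_\alpha y_\alpha)_\alpha$.

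Fix a continuous function $\theta\colon\R\to[0,1]$ which is $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$. Given $b\in B$ and $h=(\lambda_\alpha,\xi_\alpha)_\alpha\in H$, put $c_\alpha=\theta(\lambda_\alpha)$; only finitely many of these numbers are nonzero. Define elements $e^\alpha$ of $E\sqcup\{\star\}$ recursively, starting with $e^0=\star$. If $c_\alpha=0$, let $e^\alpha=e^{\alpha-1}$. Otherwise let
\begin{equation}
\label{eq:recursion}
	e^\alpha=\phi_\alpha^{-1}\bigl(b,\,(1-c_\alpha)\,y_\alpha(e^{\alpha-1})+c_\alpha\,\xi_\alpha/\lambda_\alpha\bigr),
\end{equation}
omitting the first summand when $c_\alpha=1$. If this expression is undefined, let $e^\alpha=\star$. The sequence becomes constant, and we call its final value $r(b,h)$. Note that $\pi(e^\alpha)=b$ whenever $e^\alpha\neq\star$.

Fix $e\in E$. Let $A$ be the finite set of indices with $\psi_\alpha(e)>0$, and choose $\beta\in A$ with $\psi_\beta(e)=1$. If $\|h-j(e)\|<\frac13$, then $c_\beta=1$, and $c_\alpha=0$ for $\alpha\notin A$. In a small open set $B_e\ni\pi(e)$, the sets $B_\alpha$ $(\alpha\in A)$ all cut out the same subvariety $B'_e$. For $b\in B_e\setminus B'_e$ we get $r(b,h)=\star$.

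For $b\in B'_e$, the point $e^\beta=\phi_\beta^{-1}(b,\xi_\beta/\lambda_\beta)$ depends continuously on $(b,h)$ and equals $e$ at $(\pi(e),j(e))$. Suppose that the same is true of $e^{\alpha-1}$, where $\beta<\alpha\in A$. Then $e^{\alpha-1}\in E_\alpha$ on a smaller neighborhood. There $e^\alpha$ is given by \eqref{eq:recursion}, also when $c_\alpha=0$, and so it has the same two properties. After finitely many such steps we obtain neighborhoods $B_e$ and $H_e$ such that $r$ maps $B'_e\times H_e$ continuously to $E$, equals $\star$ on the rest of $B_e\times H_e$, and satisfies $r(\pi(e),j(e))=e$. The set $\cR=\bigcup_{e\in E}B'_e\times H_e$ has the required properties.
\end{proof}

\section{Stein neighborhoods and linear problems}
\label{sec:linear}

In addition to the Cartan and Oka--Weil theorems for coherent sheaves \cite{GR}, we use four classical results.
\begin{itemize}
\item A Stein subvariety of a complex space has a basis of open Stein neighborhoods (Siu \cite{Siu}).
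\item A Stein space of bounded local embedding dimension has a proper holomorphic embedding into some $\C^n$ (Narasimhan \cite{Narasimhan}). This applies to every relatively compact Stein open set in a complex space.
\item A continuous map from a closed subset of a metrizable space to a convex subset of a normed space has a continuous extension with values in the same convex set (Dugundji \cite{Dugundji}).
\item A lower semicontinuous map from a paracompact space to the nonempty closed convex subsets of a Fr\'echet space has a continuous selection, which may be chosen to extend a given continuous selection on a closed subset (Michael \cite{Michael}; see also \cite{RS}).
\end{itemize}

The first lemma also follows from \cite[Theorem 3.2.1]{F:book}. We derive it from Siu's theorem by the embedding device of \cite{L:cylinders}.

\begin{lemma}
\label{lem:Stein}
Let $X$ be a Stein space, $X'$ a subvariety, and $K$ a compact $\cO(X)$-convex set. Let $F\colon X\to E$ be a continuous map which is holomorphic near $K$ and on $X'$. Then every open neighborhood $\Theta\subset X\times E$ of the graph of $F$ contains a Stein open set $W$ which contains the graph of $F|_{K\cup X'}$.
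\end{lemma}

\begin{proof}
Choose a Stein open set $U\Subset X$ containing $K$ on which $F$ is holomorphic, and a proper holomorphic map $\phi\colon U\to\C^m$. The union of the graph of $\phi$ with $X'\times\C^m$ is a subvariety of $X\times\C^m$, and the map $(x,w)\mapsto F(x)$ is holomorphic on it. The graph of this map is a Stein subvariety of $\Theta\times\C^m$, so it has a Stein open neighborhood $\wt W\subset\Theta\times\C^m$. Choose $\wt\phi\in\cO(X)^m$ so close to $\phi$ on $K$ that $(x,F(x),\wt\phi(x))\in\wt W$ for $x\in K$. Then $W=\{(x,e)\colon(x,e,\wt\phi(x))\in\wt W\}$ is as required.
\end{proof}

Next comes the Cartan--Oka--Weil theorem with metrizable parameters. If $\cJ\subset\cO$ is a coherent ideal sheaf, we write $[v]$ for the class of a holomorphic function $v$ modulo $\cJ$. Spaces of sections of $\cO/\cJ$ carry their canonical Fr\'echet topology. When $\cJ$ is the ideal sheaf of a subvariety, $[v]$ is the restriction of $v$, and the topology is that of locally uniform convergence.

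\begin{lemma}
\label{lem:linear}
Let $D$ be a Stein space, $\cJ\subset\cO_D$ a coherent ideal sheaf, and $U$ an open neighborhood of a compact $\cO(D)$-convex set $K$. Let $V_0$ be a closed subset of a metrizable space $V$. Consider continuous maps
\[
	u\colon V\to\cC(D,\C^n),\quad \gamma\colon V\to H^0(D,\cO/\cJ)^n,\quad \epsilon\colon V\to(0,\infty).
\]
Suppose that $u_p$ is holomorphic and has class $\gamma_p$ on $U$ for all $p\in V$, and on all of $D$ for $p\in V_0$. Then there is a continuous map $v\colon V\to\cO(D)^n$ such that $[v_p]=\gamma_p$ and $\|v_p-u_p\|_K<\epsilon(p)$ for all $p\in V$, and $v_p=u_p$ for $p\in V_0$.
\end{lemma}

\begin{proof}
Consider the convex sets
\[
	\Sigma(p)=\{v\in\cO(D)^n\colon [v]=\gamma_p,\ \|v-u_p\|_K<\epsilon(p)/2\}.
\]
By Theorem B there is $v'\in\cO(D)^n$ with $[v']=\gamma_p$. The components of $u_p-v'$ are sections of $\cJ$ over $U$, so they can be approximated on $K$ by sections of $\cJ$ over $D$. Hence $\Sigma(p)\ne\emptyset$.

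Let $v\in\Sigma(p)$ and $p_k\to p$. By the open mapping theorem there are $v_k\to v$ with $[v_k]=\gamma_{p_k}$, and then $v_k\in\Sigma(p_k)$ for large $k$. Thus $\Sigma$ is lower semicontinuous, and so is $p\mapsto\overline{\Sigma(p)}$. By Michael's theorem, the selection $p\mapsto u_p$ of the latter map extends from $V_0$ to $V$.
\end{proof}

For a nonempty finite set $\sigma$, the {\em affine simplex} and its boundary are
\[
	\Delta_\sigma=\Bigl\{z\in\C^\sigma\colon\sum_{i\in\sigma}z_i=1\Bigr\},\qquad
	\partial\Delta_\sigma=\Bigl\{z\in\Delta_\sigma\colon\prod_{i\in\sigma}z_i=0\Bigr\}.
\]
For $\emptyset\neq\tau\subset\sigma$ we identify $\Delta_\tau$ with the face $\{z_i=0\text{ for all }i\notin\tau\}$. A continuous map on a union of subvarieties which is holomorphic on each of them need not be holomorphic. In the following situation it is.

\begin{lemma}
\label{lem:union}
Let $S$ be a subvariety of a complex space $\Omega$, and let $Z'=(\partial\Delta_\sigma\times\Omega)\cup(\Delta_\sigma\times S)$. A continuous map $g\colon Z'\to E$ is holomorphic if its restrictions to $\Delta_\sigma\times S$ and to $\Delta_\tau\times\Omega$, for all $\emptyset\ne\tau\subsetneq\sigma$, are holomorphic.
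\end{lemma}

\begin{proof}
We work near a point $(z^0,\omega^0)\in Z'$ and may assume that $g$ is a function. After subtracting a local holomorphic extension of $g|_{\Delta_\sigma\times S}$, we have $g=0$ on $\Delta_\sigma\times S$. The set $I=\{i\colon z^0_i=0\}$ is a proper subset of $\sigma$, so the functions $z_i$ $(i\in I)$ belong to an affine coordinate system on $\Delta_\sigma$. For $J\subset I$, let $\rho_J$ be the map which replaces $z_i$ by $0$ for $i\in J$, leaving the other coordinates of this system and $\omega$ unchanged. The function
\[
	\wt g=\sum_{\emptyset\ne J\subset I}(-1)^{\#J+1}\,g\circ\rho_J
\]
is holomorphic near $(z^0,\omega^0)$ in $\Delta_\sigma\times\Omega$, and it vanishes on $\Delta_\sigma\times S$. On $\{z_i=0\}$, where $i\in I$, the terms for $J$ and $J\cup\{i\}$ cancel whenever $i\notin J\neq\emptyset$. The remaining term is $g$. Hence $\wt g$ extends $g$.
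\end{proof}

\section{An Oka principle for liftings with arbitrary parameters}
\label{sec:main}

To state the theorem with jets we need one more notation. Let $\cJ\subset\cO_X$ be a coherent ideal sheaf with zero set $X'$, and let $G,G'\colon X\to E$ be continuous maps that agree on $X'$. We write $G\equiv G'$ mod $\cJ\cC$ if, near each point of $X'$ and in a local embedding of $E$, the components of $G-G'$ are linear combinations of sections of $\cJ$ with continuous coefficients. We write $G\equiv G'$ mod $\cJ$ if the maps are holomorphic near $X'$ and the coefficients can be taken holomorphic. Both relations are preserved by composition with holomorphic maps of the target. If $\cJ$ is a power of the ideal sheaf of $X'$, they express agreement to a given order along $X'$.

\begin{theorem}
\label{th:main}
A holomorphic map $\pi\colon E\to B$ of complex spaces has \BOPI\ if and only if it has \POP\ (Def.\ \ref{def:POP}) for every topological space $P$ and every subset $P_0\subset P$.

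Suppose that this holds, and that the open set $U$ in Def.\ \ref{def:POP} contains $X'$. Then, for any coherent ideal sheaf $\cJ$ with zero set $X'$, the homotopy can be chosen such that $F^t_p\equiv F_p$ mod $\cJ\cC$ and $F^1_p\equiv F_p$ mod $\cJ$ for all $t$ and $p$.
\end{theorem}

\begin{proof}
BOPI is the case of POP in which $P$ is a point and $P_0=K=\emptyset$. Assume now that $\pi$ has BOPI. The statement on jets is treated at the end.

We first reduce to metrizable parameters by passing to a universal family, as in \cite{L:ANR}. Given $X$, $X'$ and $U$, let $M\subset\cC(X,E)$ consist of the maps $G$ for which $\pi\circ G$, $G|_U$ and $G|_{X'}$ are holomorphic. Since $X$ is locally compact and second countable, $\wt P=M\times(0,\infty)$ is metrizable. The subset $\wt P_0=\cO(X,E)\times(0,\infty)$ is closed. Any data $(F,\epsilon)$ define a continuous map of pairs
\[
	(P,P_0)\to(\wt P,\wt P_0),\qquad p\mapsto(F_p,\epsilon(p)).
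\]
A solution for the tautological data on $\wt P$ pulls back to a solution on $P$. From now on, $P$ is metrizable and $P_0$ is closed.

\smallskip
\noindent\textbf{Main Step:}
{\em Let $K\subset L$ be compact $\cO(X)$-convex sets, let $F$ be admissible on $K$, and let $\epsilon\colon P\to(0,\infty)$ be continuous. There is a homotopy of liftings of $f=\pi\circ F$ which starts at $F$, satisfies {\rm (ii)} and {\rm (iii)} of Def.\ \ref{def:POP}, and ends at a map that is admissible on $L$.}
\smallskip

This implies POP. Indeed, after adding a complete metric to $\dist$, we may assume that $(E,\dist)$ is complete. We may also assume that $\epsilon\le1$. Exhaust $X$ by compact $\cO(X)$-convex sets $K_0\subset K_1\subset\cdots$, each in the interior of the next, where $K_0\subset U$ is a neighborhood of $K$. For $n=1,2,\ldots$ apply the Main Step to the pair $K_{n-1}\subset K_n$ with the function $2^{-n}\epsilon$, starting from the map obtained last. Run this homotopy on the time interval $[1-2^{1-n},1-2^{-n}]$. The resulting maps $F^t$ converge uniformly on each $K_n\times P$ as $t\to1$. So the homotopy extends continuously to $t=1$, and every $F^1_p$ is holomorphic on $X$. All $F^t_p$ are holomorphic on the interior of $K_0$, and (ii) and (iii) follow.

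\smallskip
\noindent{\em Proof of the Main Step.}
By Theorem \ref{th:structure} we may fix $H$, $\cR$, $j$ and $r$ as in Proposition \ref{prop:retraction}. Choose a compact $\cO(X)$-convex neighborhood $K'\subset U$ of $K$, and Stein open sets $D$ and $D'$ with
\[
	K'\cup L\subset D\Subset D'\Subset X.
\]

\noindent{\em Part 1: A Stein model near each parameter value.}
Fix $q\in P$ and put $c_q=j\circ F_q\colon X\to H$. Let $X_q=X$ if $q\in P_0$, and $X_q=X'$ otherwise. Then $F_q$ is holomorphic on $X_q$.

By compactness there is $\delta_q>0$ such that, for each $x\in\overline{D'}$, the product of the open balls of radius $2\delta_q$ about $f_q(x)$ and $c_q(x)$ lies in one of the sets $B_e\times H_e$. By Siu's theorem, the graph of $f_q|_{D'}$ has a Stein open neighborhood $M_q\subset D'\times B$ on which $\dist(b,f_q(x))<\delta_q$. Set
\[
	N_q=\{(x,b)\in M_q\colon x\in D,\ (b,c_q(x))\in\cR\}.
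\]
Let $B_e\times H_e$ be the set chosen for a point $x_0\in D$. If $x$ is close to $x_0$ and $(x,b)\in M_q$, then $(b,c_q(x))\in B_e\times H_e$, so $(x,b)\in N_q$ exactly when $b\in B'_e$. Hence $N_q$ is a subvariety of the Stein space $M_q\cap(D\times B)$. (If $\pi$ is a submersion, the set $\cR$ is open and we can arrange that $N_q$ is all of this space.) The product structure of $\cR$ also shows that, for $(x,b)\in M_q\cap(D\times B)$ and $\|h-c_q(x)\|<\delta_q$,
\begin{equation}
\label{eq:domain}
	(b,h)\in\cR\iff(x,b)\in N_q.
\end{equation}

The graph of $F_q|_{D'}$ lies in the open set
\[
	\Theta_q=\{(x,e)\in D'\times E\colon(x,\pi(e))\in M_q,\ \|j(e)-c_q(x)\|<\delta_q/3\}.
\]
If $(x,e)\in\Theta_q$ and $x\in D$, then $(x,\pi(e))\in N_q$, by \eqref{eq:domain} with $h=j(e)$. Lemma \ref{lem:Stein} gives a Stein open set $W_q\subset\Theta_q$ containing the graph of $F_q$ over $K'\cup(X_q\cap D')$. We can take $W_q$ relatively compact in $X\times E$, so there is a proper holomorphic embedding $\iota_q\colon W_q\to\C^{n_q}$. Consider the Stein space
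\[
	\Omega_q=N_q\times\C^{n_q}.
\]
The map $(x,e)\mapsto(x,\pi(e),\iota_q(x,e))$ is a proper holomorphic embedding of $W_q\cap(D\times E)$ into $\Omega_q$. Its image is a subvariety $S_q\subset\Omega_q$. Let $g_q\colon S_q\to E$ be the holomorphic map which recovers $e$. It is a lifting of the projection to $B$.

On $S_q$ we have $\|j\circ g_q-c_q\|<\delta_q/3$. Applying Dugundji's theorem to this difference, we get a continuous map $h_q\colon\Omega_q\to H$ with
\begin{equation}
\label{eq:h}
	h_q=j\circ g_q\ \text{ on } S_q,\qquad \|h_q(x,b,w)-c_q(x)\|<\delta_q/3\ \text{ on }\Omega_q.
\end{equation}

Choose a continuous function $\eta_q\colon X\to[0,1]$ which equals $1$ near $(K'\cup X_q)\cap\overline D$ and has compact support in $\{x\colon(x,F_q(x))\in W_q\}$. Let $V_q$ be an open neighborhood of $q$ such that, for $p\in V_q$, the graph of $F_p$ lies in $\Theta_q$ over $\overline D$ and in $W_q$ over $\supp\eta_q$. If $q\notin P_0$, we also require that $V_q\cap P_0=\emptyset$. For $p\in V_q$ and $x\in D$ we then have $(x,f_p(x))\in N_q$, and we put
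\[
	u_{q,p}(x)=\eta_q(x)\,\iota_q(x,F_p(x))\in\C^{n_q},
\]
understood as $0$ outside $\supp\eta_q$. This is continuous in $(x,p)$. Whenever $\eta_q(x)=1$, we have
\begin{equation}
\label{eq:exact}
	(x,f_p(x),u_{q,p}(x))\in S_q,\qquad g_q(x,f_p(x),u_{q,p}(x))=F_p(x).
\end{equation}
In particular, \eqref{eq:exact} holds for $x$ near $K'\cup(X'\cap D)$. If $p\in P_0$, it holds for all $x\in D$, because then $q\in P_0$. The map $u_{q,p}$ is holomorphic on the interior of $K'$ and on $X'\cap D$, and it is holomorphic on $D$ if $p\in P_0$.

\smallskip
\noindent{\em Part 2: Continuous liftings over the nerve.}
Choose a locally finite open covering $\{V_i\}_{i\in I}$ of $P$, with $V_i\subset V_{q_i}$, and a partition of unity $\kappa=(\kappa_i)$ with $\supp\kappa_i\subset V_i$. In the other notation from Part 1 we abbreviate the index $q_i$ to $i$. A {\em simplex} is a nonempty finite set $\sigma\subset I$ with $V_\sigma=\bigcap_{i\in\sigma}V_i\ne\emptyset$. For each simplex put
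\[
	\Omega_\sigma=\Bigl(\,\bigcap_{i\in\sigma}N_i\Bigr)\times\prod_{i\in\sigma}\C^{n_i}.
\]
This is the fiber product of the spaces $\Omega_i$ over $D\times B$, so it is Stein. We write its points as $\omega=(x,b,(w_i)_{i\in\sigma})$. For $\emptyset\ne\tau\subset\sigma$ we denote by $\omega_\tau$ the projection of $\omega$ to $\Omega_\tau$, and we write $\omega_i=(x,b,w_i)$.

Let $S_\sigma$ be the set of $\omega\in\Omega_\sigma$ such that $\omega_i\in S_i$ for all $i\in\sigma$ and all the points $g_i(\omega_i)$ coincide. This is a subvariety of $\Omega_\sigma$, and the common value is a holomorphic map $g_\sigma\colon S_\sigma\to E$. If $\omega\in S_\sigma$, then $\omega_\tau\in S_\tau$ and $g_\tau(\omega_\tau)=g_\sigma(\omega)$.

Choose $l\in\sigma$ with $\delta_l$ maximal, and let $p\in V_\sigma$. For $x\in D$ and $i\in\sigma$ we have $\|j(F_p(x))-c_i(x)\|<\delta_i/3$. Together with \eqref{eq:h}, this gives
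\[
	\|h_i(\omega_i)-c_l(x)\|<\delta_i/3+\delta_i/3+\delta_l/3\le\delta_l\qquad(\omega\in\Omega_\sigma).
\]
Hence \eqref{eq:domain} implies the following.
\begin{itemize}
\item[($\dagger$)] If $\omega=(x,b,w)\in\Omega_\sigma$ and $p\in V_\sigma$, then $(b,h)\in\cR$ for every convex combination $h$ of $j(F_p(x))$ and the vectors $h_i(\omega_i)$, $i\in\sigma$.
\end{itemize}
We can therefore define a continuous lifting $\Phi^0_\sigma\colon\Delta_\sigma\times\Omega_\sigma\to E$ of the holomorphic map $(z,\omega)\mapsto b$ by
\[
	\Phi^0_\sigma(z,\omega)=r\biggl(b,\ \frac{\sum_{i\in\sigma}|z_i|\,h_i(\omega_i)}{\sum_{i\in\sigma}|z_i|}\biggr).
\]

\noindent{\em Part 3: Holomorphic liftings over the nerve.}
We extend these maps to homotopies $\Phi^s_\sigma$ $(s\ge0)$ of liftings of $(z,\omega)\mapsto b$, such that
\begin{itemize}
\item[($\alpha$)] $\Phi^s_\sigma(z,\omega)=\Phi^s_\tau(z,\omega_\tau)$ if $\tau\subset\sigma$ and $z\in\Delta_\tau$,
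\item[($\beta$)] $\Phi^s_\sigma(z,\omega)=g_\sigma(\omega)$ if $\omega\in S_\sigma$,
\item[($\gamma$)] for $s\ge\#\sigma$, the map $\Phi^s_\sigma$ is holomorphic and independent of $s$.
\end{itemize}
At $s=0$, condition ($\alpha$) is clear, and ($\beta$) follows from \eqref{eq:h} and Proposition \ref{prop:retraction} (a).

We use induction on $k=\#\sigma$. The map $\Phi^0_\sigma$ and the homotopies already constructed for the proper faces define, by ($\alpha$), a continuous lifting on $T\times\Omega_\sigma$, where
\[
	T=(\Delta_\sigma\times\{0\})\cup(\partial\Delta_\sigma\times[0,k-1]).
\]
This lifting equals $g_\sigma(\omega)$ on $T\times S_\sigma$. Since $\partial\Delta_\sigma$ is a subpolyhedron of $\Delta_\sigma$, there is a retraction of $\Delta_\sigma\times[0,k-1]$ onto $T$; for $k=1$ it is the identity. Composing with it, and leaving $\omega$ unchanged, we obtain liftings $\Phi^s_\sigma$ for $0\le s\le k-1$ which satisfy ($\alpha$) and ($\beta$).

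By ($\beta$), by ($\gamma$) for the proper faces, and by Lemma \ref{lem:union}, the map $\Phi^{k-1}_\sigma$ is holomorphic on the subvariety
\[
	Z'_\sigma=(\partial\Delta_\sigma\times\Omega_\sigma)\cup(\Delta_\sigma\times S_\sigma)
\]
of the Stein space $\Delta_\sigma\times\Omega_\sigma$. Now BOPI gives a homotopy of liftings $\Phi^s_\sigma$ $(k-1\le s\le k)$, fixed on $Z'_\sigma$, which ends at a holomorphic map $G_\sigma$. Put $\Phi^s_\sigma=G_\sigma$ for $s\ge k$. The homotopies for the proper faces are constant for $s\ge k-1$, so ($\alpha$) continues to hold. Conditions ($\beta$) and ($\gamma$) hold as well, and the induction is complete.

\smallskip
\noindent{\em Part 4: The deformation of $F$.}
Call a simplex $\sigma$ {\em adapted} to $p$ if $p\in V_\sigma$ and $\kappa_i(p)=0$ for $i\notin\sigma$. We then regard $\kappa(p)$ as a point of $\Delta_\sigma$. For $x\in D$ and vectors $w_i\in\C^{n_i}$ put
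\[
	\Psi^s(p,x,w)=\Phi^s_\sigma\bigl(\kappa(p),x,f_p(x),(w_i)_{i\in\sigma}\bigr),\qquad 0\le s\le\infty,
\]
where $\Phi^\infty_\sigma=G_\sigma$. By ($\alpha$), this is independent of the adapted simplex and depends only on those $w_i$ with $\kappa_i(p)\neq0$. For each $p_0\in P$, the simplex $\{i\colon p_0\in\supp\kappa_i\}$ is adapted to all $p$ near $p_0$. By ($\gamma$), it follows that $\Psi^s(p,x,w)$ is continuous in all variables, including at $s=\infty$. The map $G=\Psi^\infty$ is holomorphic in $(x,w)$.

Write $u_p=(u_{i,p})$, where $i$ runs through the finitely many indices with $p\in V_i$. Let $\Lambda$ be the set of $(x,p)\in D\times P$ such that $\eta_i(x)=1$ for all these indices. By Part 1,
\[
	\Lambda\supset\bigl((K'\cup(X'\cap D))\times P\bigr)\cup(D\times P_0).
\]
From \eqref{eq:exact} and ($\beta$) we get
\begin{equation}
\label{eq:fixed}
	\Psi^s(p,x,u_p(x))=F_p(x)\qquad\text{for }(x,p)\in\Lambda\text{ and }0\le s\le\infty.
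\end{equation}

We now deform $F$ over $D\times P$ by three successive homotopies of liftings of $f$. The first is
\[
	r\Bigl(f_p(x),\ (1-t)\,j(F_p(x))+t\sum_i\kappa_i(p)\,h_i\bigl(x,f_p(x),u_{i,p}(x)\bigr)\Bigr),\quad 0\le t\le1.
\]
It is defined by ($\dagger$), and it joins $F_p(x)$ to $\Psi^0(p,x,u_p(x))$. It is fixed on $\Lambda$, by \eqref{eq:h} and \eqref{eq:exact}. The second is $\Psi^s(p,x,u_p(x))$ for $0\le s\le\infty$. It is fixed on $\Lambda$ by \eqref{eq:fixed}, and it ends at $G(p,x,u_p(x))$.

For the third, choose a continuous function $\epsilon'\colon P\to(0,\infty)$ such that
\[
	\dist\bigl(G(p,x,w),F_p(x)\bigr)<\epsilon(p)
\]
whenever $x\in K$ and $|w_i-u_{i,p}(x)|<\epsilon'(p)$ for all $i$ with $\kappa_i(p)\ne0$. Near any given point of $P$ a small constant has this property, by \eqref{eq:fixed}, continuity, and compactness of $K$. A partition of unity then gives $\epsilon'$.

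For each $i$ apply Lemma \ref{lem:linear} to the family $u_{i,p}$, with the parameter pair $V_i\cap P_0\subset V_i$, the interior of $K'$ as the neighborhood of $K$, the ideal sheaf of $X'\cap D$, and $\gamma_p=u_{i,p}|_{X'\cap D}$. We obtain holomorphic maps $v_{i,p}\colon D\to\C^{n_i}$, continuous in $p\in V_i$. They agree with $u_{i,p}$ on $X'\cap D$, are $\epsilon'(p)$-close to $u_{i,p}$ on $K$, and equal $u_{i,p}$ when $p\in P_0$. With $v_p=(v_{i,p})$, the third homotopy is
\begin{equation}
\label{eq:third}
	G\bigl(p,x,\ u_p(x)+t\,(v_p(x)-u_p(x))\bigr),\qquad0\le t\le1.
\end{equation}
It is fixed for $x\in X'$ and for $p\in P_0$. It is holomorphic on the interior of $K'$ and $\epsilon(p)$-close to $F_p$ on $K$. At $t=1$ it is holomorphic on all of $D$.

Let $\widehat F^t$ $(t\in[0,1])$ be the concatenation of the three homotopies, suitably reparametrized. Choose a continuous function $\chi\colon X\to[0,1]$ with compact support in $D$ which equals $1$ near $K'\cup L$. Put $F^t_p(x)=\widehat F^{\,t\chi(x)}_p(x)$ for $x\in D$, and $F^t_p(x)=F_p(x)$ for $x\notin D$. This homotopy proves the Main Step.

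\smallskip
\noindent{\em Interpolation of jets.}
Let $F^*$ denote the original family, which is now holomorphic on a neighborhood of $K\cup X'$. Add to the hypotheses of the Main Step that $F_p\equiv F^*_p$ mod $\cJ\cC$ on $X$, that $F_p\equiv F^*_p$ mod $\cJ$ on the neighborhood $U$ of $K$ used there, and that $F_p=F^*_p$ for $p\in P_0$. These hold at the start of the induction.

The maps $u^*_{i,p}(x)=\iota_i(x,F^*_p(x))$ are defined, continuous, and holomorphic in $x$ on a neighborhood of $(X'\cap D)\times V_i$. Their classes define a continuous map $V_i\to H^0(D,\cO/\cJ)^{n_i}$. We use it as $\gamma$ when applying Lemma \ref{lem:linear}, now with the ideal sheaf $\cJ$. The added hypotheses ensure that the lemma applies. Then $v_p\equiv u^*_p$ mod $\cJ$, and hence $v_p\equiv u_p$ mod $\cJ\cC$.

For fixed $p$, the set $\Lambda$ contains all $(x,p)$ with $x$ near $X'\cap D$. At these points $F^t_p$ is given by \eqref{eq:third}, with $t$ replaced by a continuous function of $x$. By \eqref{eq:fixed} it is congruent to $F_p$, and so to $F^*_p$, mod $\cJ\cC$. Moreover, ($\beta$) gives $G(p,x,u^*_p(x))=F^*_p(x)$ near $X'\cap D$. Therefore $F^1_p=G(p,\cdot,v_p)\equiv F^*_p$ mod $\cJ$ on the interior of $\{\chi=1\}$, which contains $L$. So the added hypotheses pass to the next step of the induction. The congruence mod $\cJ$ passes to the limit, since the sections of a coherent ideal sheaf are closed under locally uniform convergence.
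\end{proof}

\section{Retractions, fibrations, ascent and descent}
\label{sec:spaces}

We now deduce Theorem \ref{th:spaces} from Theorem \ref{th:main}.

\smallskip
\noindent{\em Proof of (i):}
Let $P$ be the space of continuous maps $p\colon X\to E$ for which $\pi\circ p$ is holomorphic, and let $P_0=\cO(X,E)$. The evaluation map $F(x,p)=p(x)$ is continuous, since $X$ is locally compact. Apply POP to it, with the compact set and the subvariety both empty. Then $(p,t)\mapsto F^t_p$ is the required deformation retraction.

\smallskip
\noindent{\em Proof of (ii):}
Let $T$ be any topological space, and set $P=T\times[0,1]$ and $P_0=T\times\{0\}$. A homotopy lifting problem on $T$ consists of a continuous family of holomorphic maps $f\colon X\times P\to B$, together with a continuous lifting of $f$ over $(X\times P_0)\cup(X'\times P)$ which is holomorphic in the first variable. The pair $(X,X')$ is triangulable, so $X'\times T\hookrightarrow X\times T$ is a closed cofibration. A Hurewicz fibration has the homotopy lifting property relative to any closed cofibration \cite{Strom}. Hence the partial lifting extends to a continuous lifting $F\colon X\times P\to E$. This map is admissible on $K=\emptyset$, and the map $F^1$ furnished by POP solves the lifting problem.

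\smallskip
\noindent{\em Proof of (iii):}
By Theorem \ref{th:main}, $\pi$ is an Oka map. The source of an Oka map between connected manifolds is an Oka manifold if and only if the target is one \cite[Theorem 3.15]{F:recent}. So both $E$ and $B$ have BOPI, and we apply Theorem \ref{th:main} to the maps $E\to point$ and $B\to point$. \qed

\begin{remark}
An, Du, Guo, Wang and Xie \cite{ADGWX} recently proved that a complex manifold is Oka if and only if it is dominable by a Euclidean space at every point. In particular, the Oka property of a manifold can be checked on an open covering. By Theorem \ref{th:main}, these local conditions imply POP for all parameter spaces.

The corresponding localization in the total space fails for maps. Let $\Omega\subsetneq\C^2$ be a Runge domain biholomorphic to $\C^2$, let $\D\subset\C$ be the open unit disc, and consider the projection
\[
	\pi\colon E=(\C\times\Omega)\cup(\D\times\C^2)\to\C.
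\]
On each of the two open pieces, $\pi$ is a trivial bundle with fiber $\C^2$. It is a Serre microfibration with contractible fibers, hence a Serre fibration \cite[Lemma 2.2]{Weiss}. If $z\mapsto(z,g(z))$ is a holomorphic section, then $g(0)$ lies in the polynomial hull of the compact set $g(\partial\D)\subset\Omega$, so $g(0)\in\Omega$. A continuous section, however, can take any value over $0$. Thus $\pi$ does not have BOPI. The hypothesis of Theorem \ref{th:main} therefore cannot be replaced by the existence of dominating fiber-sprays on small open subsets of $E$. \qed
\end{remark}

\end{document}
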